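\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\Lf}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Cosmological billiards on sets of large measure]
{Cosmological billiards on sets of large measure\\
for open sets of initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

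\begin{abstract}
We prove that, for an open set of analytic initial data with no symmetry
assumed, the approach to the singularity follows a typical orbit of the
cosmological billiard along all timelines outside a set of small measure.
The result holds for the Einstein vacuum equations in spacetime dimensions
five to ten and for the Einstein--Maxwell equations in dimension four.
\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{Oscillatory singularities}

The basic model of a spacelike singularity is the Kasner metric
\[
-dt^2+\sum_{a=1}^d t^{2p_a}(dx^a)^2,\qquad \sum p_a=\sum p_a^2=1 .
\]
The two relations define the \emph{Kasner sphere}. Belinskii, Khalatnikov
and Lifshitz (BKL) proposed that near a general singularity the points of
space decouple, and that each of them passes through infinitely many Kasner
regimes, with exponents changing by an explicit chaotic rule
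\cite{BKL70,BKL82}. The rule is reflection in the walls of a billiard table
in hyperbolic space. The proposal concerns general solutions and typical
points, and may be put as follows:
\begin{center}
\emph{for an open set of initial data, a typical point of space\\
follows a typical orbit of the billiard.}
\end{center}
It asks for much more than the existence of oscillations. The statistical
predictions of the theory, such as the Gauss law for the lengths of eras
\cite{KLKSS}, concern orbits which come arbitrarily close to the corners of
the table and go arbitrarily far into its cusps.

\subsection{Historical remarks}

Oscillations were first found in homogeneous models \cite{Mis,BKL70}.
Demaret, Henneaux, Spindel and their coauthors argued that in vacuum they
persist up to spacetime dimension ten and then disappear \cite{DHS,DHHST}.
The billiard tables were identified with Weyl chambers in \cite{DHJN}.
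Damour, Henneaux and Nicolai gave the general formulation in Iwasawa
variables, and predicted that the Iwasawa frame freezes \cite{DHN}; see also
\cite{DdB,UEWE}. These arguments are formal. A weak version of the picture,
asking only for open sets of vacuum metrics which oscillate along geodesics
of unbounded curvature, is \cite[Conjecture 6.10]{CGP}.

For homogeneous spacetimes the equations are ordinary differential
equations and much has been proved. Ringstr\"om identified the Bianchi IX
attractor \cite{Rin}. Stable manifolds of chains of Kasner regimes were
constructed in \cite{Beg,LHWG,RT1}, and B\'eguin and Dutilleul showed that
they fill a set of positive measure \cite{BD}.

Without symmetry, the non-oscillatory regimes are well understood, first for
analytic solutions \cite{AR,DHRW} and later in Sobolev spaces \cite{FRS}.
This covers vacuum in dimensions eleven and higher. In the oscillatory
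regime, Berger and Moncrief obtained a finite dimensional family of
$U(1)$-symmetric examples by transforming homogeneous ones \cite{BM}.
Reiterer and Trubowitz constructed one inhomogeneous bounce as a formal
power series \cite{RT2}, and Li proved that a bounce occurs for open sets of
Gowdy symmetric data \cite{Li}. We know of no earlier proof of the billiard
picture on a set of points of positive measure for an open set of
inhomogeneous data, for any matter model or dimension.

\subsection{The billiard}

We treat two systems, in $d$ space dimensions:
\begin{itemize}
\item[(V)] the Einstein vacuum equations, with $4\le d\le 9$;
\item[(EM)] the Einstein--Maxwell equations, with $d=3$.
\end{itemize}
Time is oriented towards the singularity. Initial data consist of a metric
$g$, a second fundamental form $K$, with $\tr K>0$ for contraction, and in
case (EM) vector fields $E,B$. Terms containing $E$ or $B$ are to be omitted
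in case (V). In coordinates put
\[
J=\sqrt{\det g},\qquad \kappa=J\,(K^i{}_j),\qquad \E=JE,\qquad \B=JB .
\]
Following \cite{DHN}, write
\[
g=\sum_a e^{-2\beta_a}\,\theta^a\otimes\theta^a,\qquad
\theta^a=dx^a+\sum_{j>a}\theta^a_j\,dx^j ,
\]
and let $e_a$ be the dual frame. Let $k^a{}_b=\theta^a(\kappa e_b)$,
$\E^a=\theta^a(\E)$, $\B^a=\theta^a(\B)$, and
\[
v_a=k^a{}_a,\qquad P_{ab}=k^b{}_a\quad(a<b).
\]
The symmetry of $K$ says that $k^a{}_b=e^{-2(\beta_b-\beta_a)}P_{ab}$ for
$a<b$. We call $\beta,\theta,v,P,\E,\B$ \emph{the variables}.

For $v\in\C^d$ let $\tr v=\sum v_a$, and give $\R^d$ the Lorentzian form
$\ip vv=\sum v_a^2-(\tr v)^2$, with future $\tr v>0$. Put
\[
\alpha_*(\beta)=\tr\beta+\beta_1-\beta_{d-1}-\beta_d,\qquad
\lambda_*=d\theta^1(e_{d-1},e_d).
\]
The \emph{walls} $\alpha_j$, their \emph{coefficients} $\lambda_j$ and the
vectors $\alpha_j^\vee$ are as follows, where $\mathbf e_a$ is the standard
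basis:
\[
\begin{array}{llll}
1\le j<d: & \alpha_j=\beta_{j+1}-\beta_j, & \lambda_j=2P_{j,j+1}, &
 \alpha_j^\vee=\mathbf e_{j+1}-\mathbf e_j;\\[2pt]
\text{case (V)}: & \alpha_0=\alpha_*, & \lambda_0=\lambda_*, &
 \alpha_0^\vee=\mathbf e_1-\mathbf e_{d-1}-\mathbf e_d;\\[2pt]
\text{case (EM)}: & \alpha_0=\beta_1=\tfrac12\alpha_*, &
 \lambda_0^2=(\E^1)^2+(\B^1)^2, & \alpha_0^\vee=(2,-2,-2).
\end{array}
\]
The Lorentzian reflection in the $j$th wall is
$S_jv=v-\alpha_j(v)\alpha_j^\vee$. The cone
$\mathcal C=\{\alpha_j\ge0\text{ for all }j\}$ lies in the closed future
light cone, and meets the hyperboloid $\ip\gamma\gamma=-1$ in a Coxeter
simplex $\Delta$ of finite volume \cite{DHJN,DHN}. This is where $d\le9$ is
needed.

Given $q$ in the interior of $\Delta$ and a future null vector $p$, start at
$q$ with velocity $p$, move along straight lines in $\mathcal C$, and
reflect in the walls. For $n\ge0$ let $q_n$ be the successive collision
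points, $i_n$ the walls hit, and $p_n$ the incoming velocities. With
$w_0=I$ and $w_{n+1}=S_{i_n}w_n$ we have
\[
p_n=w_np,\qquad q_n\in w_nq+\R p_n .
\]
The radial projection of this path is a billiard orbit in $\Delta$.

To parametrize null directions, take future null vectors $f_\pm$ with
$\ip{f_+}{f_-}=-1$, identify their orthogonal complement with Euclidean
$\R^{d-2}$, and put
\[
p(y)=f_++y+\tfrac12\ip yy f_- .
\]
We take $f_+$ with nonzero first component. After replacing $f_\pm$ by
$t^{\pm1}f_\pm$ with $t$ large, the first component of $p(y)$ has no zero in
the complex polydisc of radius $3$. We write points of space as
$x=(x^1,y,x^d)$.

\subsection{Finite time leaves}

Our method comes from Holland and Luzzatto \cite{HL}, who develop an idea of
Benedicks and Carleson \cite{BC}. They obtain a stable manifold as the limit
of canonical finite time leaves, each defined by finitely many iterates on a
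shrinking neighbourhood. One summability estimate makes the leaves a Cauchy
sequence, and a second estimate keeps each leaf inside the next
neighbourhood. The derivatives may be unbounded, and no uniform domain of
definition is needed.

This suits the Einstein equations, because we do not know beforehand at
which points the solution can be continued. We fix a billiard orbit, with
parameter $u$. After $n$ collisions we undo the $n$ reflections and read off
a parameter $U_n(x)$ from the solution. The finite time leaf is the surface
$\Lf^{(n)}=\{U_n=u\}$, and we solve for the next collision only in a thin
complex tube around it. The distances between successive leaves are summable
and much smaller than the radii of the tubes. The limit leaf is a stable
set: all its points are asymptotic to the chosen orbit.

Two further observations make this work. First, the lapse can be chosen so
that a collision happens simultaneously throughout the tube, which keeps the
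complex poles of the solution out of it. Second, in cases (V) and (EM) no
derivative of the impulse of a collision enters the wall coefficients. This
lets us use tubes much thinner than the natural scale of the billiard, and
the room gained pays for the excursions of a typical orbit.

\subsection{Main Results}

By \emph{analytic data} we mean a solution of the constraint equations on
$(-2,2)^d$ whose variables extend to bounded holomorphic functions on the
polydisc of radius $2$ in $\C^d$. We use the supremum norm
$\|\cdot\|_\infty$ on this polydisc. The first condition places the data
near the singularity, with exponents which vary in space:
\begin{equation}\tag{$*$}
\|\beta-Hq\|_\infty<\eps H,\qquad \|\eps^{-1}v-p(y)\|_\infty<\eps .
\end{equation}
The second says that every wall is present:
\begin{equation}\tag{$**$}
\|(\theta,P,\E,\B)\|_\infty<A,\qquad
\lambda_j^2>A^{-2}\ \text{ on }[-1,1]^d\quad(0\le j<d).
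\end{equation}
Both conditions are open.

\begin{maintheorem}
Consider case (V) or (EM). For almost every $q\in\Delta$, and all $A\ge10$
and $\eta>0$, there is $\eps_0>0$ such that the following holds for
$0<\eps\le\eps_0$ and $H\ge1/\eps$.

The open set of analytic data satisfying $(*)$ and $(**)$ is not empty. For
any data in it there are a compact set $X\subset[-1,1]^d$, of Lebesgue
measure at least $(1-\eta)2^d$, and a continuous map $u:X\to\R^{d-2}$. The
fibres of $u$ are smooth surfaces, and $u$ sends Lebesgue measure to an
absolutely continuous measure.

For $x\in X$ let $(q_n,p_n)$ be the billiard orbit of $(q,p(u(x)))$. The
maximal globally hyperbolic development contains a region $\M_x$ foliated by
spacelike discs, starting from a neighbourhood $\Sigma_0$ of $x$ in the
initial slice. Transport the coordinates along the normals. There are
successive discs $\Sigma_1,\Sigma_2,\dots$ of the foliation such that:
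\begin{enumerate}
\item $\Sigma_n$ is a coordinate ball about $x$ of radius $O(e^{-n^2/5})$,
and $\M_x$ contains the causal past of each of its points, back to the
initial slice.
\item On $\Sigma_n$, both $v/\tr v$ and the suitably ordered eigenvalues of
$K/\tr K$ equal $p_n/\tr p_n+O(e^{-n^2/5})$. The hyperbolic distance between
the rays through $\beta|_{\Sigma_{n+1}}$ and $q_n$ tends to zero.
\item The values of $\theta$ and $\lambda_j^2$ at the centre of $\Sigma_n$
converge, and the limits of the $\lambda_j^2$ are positive.
\item The normal curve through $x$ crosses every $\Sigma_n$, and so does
some timelike geodesic. Any causal curve from $\Sigma_0$ which does so has
finite length, and the Kretschmann scalar is unbounded along it.
\end{enumerate}
\end{maintheorem}

\begin{corollary}
For almost every $x\in X$ the statistical laws of the billiard hold. In case
(V), the exponents $v/\tr v$ on $\Sigma_n$ equidistribute with respect to a
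probability measure of full support on the Kasner sphere, which depends only
on $d$. In case (EM), eras of length $m$ occur with frequency
$\log_2\bigl(1+\frac1{m(m+2)}\bigr)$.
\end{corollary}

The theorem does not give the whole BKL conjecture. The data are analytic
and already close to the singularity, and nothing is claimed outside $X$.
The vacuum equations with $d=3$ are not covered, for a reason explained at
the end of Section \ref{s:collision}.

In Section \ref{s:data} we exhibit data satisfying the two conditions. In
Section \ref{s:finite} we solve the Einstein equations through one
collision. In Section \ref{s:leaves} we estimate typical billiard orbits and
construct the finite time leaves. In Section \ref{s:limit} we pass to the
limit, estimate the measure of $X$, and describe the spacetime.

\section{Explicit initial data}\label{s:data}

In Gaussian units the Hamiltonian constraint is
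\begin{equation}\label{ham}
\ip vv=J^2\,\mathrm{Scal}_g-2\sum_{a<b}e^{-2(\beta_b-\beta_a)}P_{ab}^2
-2g(\E,\E)-2g(\B,\B).
\end{equation}
Put $\pi=k-(\tr v)I$ and $\pi_c=\pi^c{}_c=\ip v{\mathbf e_c}$. The momentum
constraint says that
\begin{equation}\label{mom}
\dv\Bigl(\sum_b\pi^b{}_c\,e_b\Bigr)
-\sum_{a,b}\pi^b{}_a\,d\theta^a(e_c,e_b)+\sum_a\pi_a\,e_c\beta_a
\end{equation}
vanishes in case (V), and is a fixed nonzero multiple of
$(\E\times\B)(e_c)$ in case (EM). In the latter case we also need
$\dv\E=\dv\B=0$. Here and below $\dv$, $\curl$ and $\times$ are the
coordinate operations.

\begin{proposition}
For $q$ in the interior of $\Delta$, $\eps$ small and $H\ge1/\eps$, there
are analytic data satisfying $(*)$ and $(**)$ with $A=10$.
\end{proposition}

\begin{proof}
All functions will be independent of $x^1$. Take $\beta=Hq$ and
\begin{gather*}
\pi_c=\eps\ip{p(y)}{\mathbf e_c}\quad(c\ge2),\qquad
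P_{c,c+1}=1\quad(c\le d-2),\\
P_{cd}=\delta_{c,d-1}-x^d\,\partial_c\pi_c\quad(2\le c\le d-1).
\end{gather*}
Since $p$ is quadratic, the function
$F=x^d\sum_{b=2}^{d-1}e^{-2(\beta_d-\beta_b)}\partial_b^2\pi_b$ is a
constant multiple of $x^d$.

In case (V) take $\theta^1=dx^1+x^{d-1}dx^d$, $\theta^a=dx^a$ for $a>1$, and
$P_{1,d-1}=F$, and let the remaining $P_{ab}$ vanish. Then $\lambda_0=1$,
and \eqref{mom} becomes
\[
\partial_c\pi_c+\sum_{b>c}\partial_bP_{cb}
+\sum_{b<c}e^{-2(\beta_c-\beta_b)}\partial_bP_{bc}
-\delta_{c,d-1}P_{1d}+\delta_{cd}P_{1,d-1},
\]
which is zero for every $c$. In case (EM) take $\theta^a=dx^a$ and
$P_{13}=0$. Then \eqref{mom} equals $-\delta_{c3}F$, so we take
$\E=\partial_1$ and $\B$ the appropriate constant multiple of $F\partial_2$.

So far $\pi_1$ is free. Thus $v=\eps(p(y)+t\mathbf f)$, where
$\ip{\mathbf f}{\cdot}$ is the first coordinate and $t$ is an arbitrary
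function of $(y,x^d)$. The right side of \eqref{ham} does not involve $t$
and is $O(e^{-cH})$. Since $\ip{\mathbf f}{p(y)}\ne0$, this quadratic
equation has a holomorphic root $t=O(H^2e^{-cH})$, real at real points.
Both conditions follow.
\end{proof}

\begin{remark}
The symmetry of this example plays no further part. Near it, the Hamiltonian
constraint determines $\pi_1$, and the other constraints form a
Cauchy--Kovalevskaya system in $x^d$ for the $\pi^d{}_c$ and $\E^d,\B^d$.
The metric and the remaining components are free functions of all the
coordinates.
\end{remark}

\section{Finite time solutions}\label{s:finite}

\subsection{Notation}

All functions are holomorphic in the space variables and real at real
points. For a compact set $\Lf\subset\R^d$, the \emph{tube} $\Lf[r]$ is the
union of the open balls in $\C^d$ of radius $r$ centred on $\Lf$. We write
$C,c$ for positive constants.

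Let $T$ be a large parameter. A quantity is \emph{tempered} if it is
$O(e^{C\sqrt T})$, and \emph{negligible} if it is $O(e^{-T/4+C\sqrt T})$. By
Cauchy's estimate, differentiation preserves both properties if the radius
is reduced by an amount whose inverse is tempered. The constants in the
conclusions of this section depend only on those in the hypotheses.

We separate the quantities which will converge from those which may grow:
\[
\Lambda=\begin{cases}
(\theta,\lambda_0,\dots,\lambda_{d-1})&\text{in case (V)},\\
(\theta,\E^1,\B^1,\lambda_1,\lambda_2)&\text{in case (EM)},\end{cases}
\qquad Z=(\partial\theta,P,\E,\B).
\]

\subsection{The equations}

We use metrics $-N^2d\tau^2+g$ with $N=\nu J$, where $\nu=\nu(x)$ is
prescribed and is positive at real points. The evolution equations are
\begin{equation}\label{adm}
\begin{gathered}
\dot g=-2\nu g\kappa,\qquad
\dot\E=\curl(\nu g\B),\qquad \dot\B=-\curl(\nu g\E),\\
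\dot\kappa=\mathcal R+\nu\sum_{\mathcal F=\E,\B}
\bigl(2\mathcal F\otimes g\mathcal F-g(\mathcal F,\mathcal F)I\bigr),
\qquad \mathcal R=J(N\,\mathrm{Ric}_g-\nabla\nabla N),
\end{gathered}
\end{equation}
with one index of $\mathcal R$ raised. By the Bianchi identities, analytic
solutions preserve the constraints, and then solve the full field equations.

Call a linear form \emph{mixed} if it is a combination of the $\alpha_j$
with nonnegative integer coefficients, at least two of them nonzero. The
forms $\beta_b-\beta_a$ with $b>a+1$ are mixed, and so are
$\beta_2,\beta_3$ in case (EM). For $b<c$ the form
\[
\phi_{abc}=\tr\beta+\beta_a-\beta_b-\beta_c
=\alpha_*+(\beta_a-\beta_1)+(\beta_{d-1}-\beta_b)+(\beta_d-\beta_c)
\]
is mixed unless $(a,b,c)=(1,d-1,d)$. In particular every
$\tr\beta-\beta_c$ is mixed. A \emph{remainder} is a finite sum of terms
$e^{-\phi(\beta)}\Psi$, where $\phi$ is mixed and $\Psi$ is a polynomial in
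$\nu^{\pm1}$, the variables, and their space derivatives of order at most
two. We write $\simeq$ for equality up to a remainder. Put
\[
\mu_j=\nu\lambda_je^{-2\alpha_j}\ \ (1\le j<d),\qquad \mu_0=\mu_d=0,\qquad
\mu_*=\nu\lambda_*e^{-2\alpha_*},\qquad \chi=\nu e^{-2\beta_1}.
\]
The next lemma is the wall expansion of \cite{DHN}, with the derivative
terms that we need made explicit.

\begin{lemma}\label{l:eq}
With the terms in square brackets present only in case (EM),
\begin{align*}
\dot\beta&=\nu v,\qquad\qquad \dot\theta^j\simeq-\mu_j\theta^{j+1},\\
\dot v&\simeq\tfrac12\sum_{j=0}^{d-1}\nu\lambda_j^2e^{-2\alpha_j}\alpha_j^\vee
 +\bigl[\tfrac14\nu\lambda_*^2e^{-4\alpha_0}\alpha_0^\vee\bigr],\\
\dot P_{ab}&\simeq\mu_{a-1}P_{a-1,b}-\mu_bP_{a,b+1}+Q_{ab}
 +\bigl[2\delta_{a1}\chi(\E^1\E^b+\B^1\B^b)\bigr],\\
\bigl[\dot\E&\simeq\curl(\chi\B^1\theta^1),\qquad
 \dot\B\simeq-\curl(\chi\E^1\theta^1)\bigr].
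\end{align*}
Here
\begin{equation}\label{Q}
2Q_{ab}=\mu_*\Gamma_{ab}+\delta_{a1}\bigl(\delta_{b,d-1}\dv(\mu_*e_d)
-\delta_{bd}\dv(\mu_*e_{d-1})\bigr),
\end{equation}
where $\Gamma_{ab}$ is a linear combination, with constant coefficients, of
the functions $d\theta^c(e_{c'},e_{c''})$.
\end{lemma}

\begin{proof}
Regard $\theta$ as a matrix. Then $\Xi=\dot\theta\theta^{-1}$ is strictly
upper triangular, and the equation for $g$ gives $\dot\beta=\nu v$ and
$\Xi^a{}_b=-2\nu e^{-2(\beta_b-\beta_a)}P_{ab}$. Also
$\dot k=[\Xi,k]+\theta\dot\kappa\theta^{-1}$. The commutator gives the terms
with $j\ge1$. The Maxwell terms follow from
$g\E=\sum e^{-2\beta_a}\E^a\theta^a$ and the same formula for $\B$. It
remains to find the frame components $\mathcal R^b{}_a$ for $a\le b$.

Let $\hat\theta^a=e^{-\beta_a}\theta^a$, with dual frame $\hat e_a$, and put
$\hat C^a_{bc}=d\hat\theta^a(\hat e_b,\hat e_c)$ and
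$\hat C_c=\sum_a\hat C^a_{ac}$. Then
\[
\mathrm{Scal}_g=-\tfrac14\sum(\hat C^a_{bc})^2
-\tfrac12\sum\hat C^a_{bc}\hat C^b_{ac}-\sum\hat C_c^2
+2\sum\hat e_c\hat C_c .
\]
For $b<c$, $J\hat C^a_{bc}$ is $e^{-\phi_{abc}}$ times a polynomial in
$\theta,\partial\theta,\partial\beta$, and
$J\hat e_c=e^{-(\tr\beta-\beta_c)}e_c$. Hence
\begin{equation}\label{scal}
NJ\,\mathrm{Scal}_g\simeq-\tfrac12\nu\lambda_*^2e^{-2\alpha_*},\qquad
\tr\mathcal R=NJ\,\mathrm{Scal}_g-\partial_i(\nu J^2g^{ij}\partial_j\log N)
\simeq-\tfrac12\mu_*\lambda_* .
\end{equation}
Now vary the metric, keeping $\nu$ fixed, by
$\delta\theta^a=\sum_{b>a}\xi^a{}_b\theta^b$ and
$\delta\beta_a=-\xi^a{}_a$, where $\xi$ is upper triangular, trace free and
compactly supported. Then $J$ and $N$ do not vary, and the first variation
formula for scalar curvature gives
\[
\delta\int NJ\,\mathrm{Scal}_g\,dx=-2\int\sum\xi^a{}_b\,\mathcal R^b{}_a\,dx .
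\]
The variational derivative of a remainder is a remainder, so we need only
vary the leading term in \eqref{scal}. We have
\[
\delta\lambda_*=e_{d-1}\xi^1{}_d-e_d\xi^1{}_{d-1}
+\sum_{a<b}\Gamma_{ab}\xi^a{}_b ,
\]
with $\Gamma_{ab}$ as stated. Integration by parts gives
$\mathcal R^b{}_a\simeq Q_{ab}$ for $a<b$. The diagonal variations, together
with the trace in \eqref{scal}, give
$(\mathcal R^a{}_a)_a\simeq\frac12\mu_*\lambda_*
(\mathbf e_1-\mathbf e_{d-1}-\mathbf e_d)$. These are identities between
jets, so they also hold for holomorphic fields.
\end{proof}

\subsection{Short time existence}

For existence we use lapse-normalized frame variables, similar to those of
\cite{UEWE}. Given an orthonormal frame $\hat e_a$, put $D_a=N\hat e_a$, and
let $W$ be the array of frame components
\[
NK_{ab},\qquad N\hat C^a_{bc},\qquad \hat e_aN,\qquad NE_a,\qquad NB_a .
\]
In the frame $e^{\beta_a}e_a$ we have
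$D_a=\nu e^{-(\tr\beta-\beta_a)}e_a$, and $W$ is a polynomial in the
$e^{-\alpha_j}$, $\nu^{\pm1}$, the variables and their first derivatives.

\begin{lemma}\label{l:short}
There is $c_0>0$, depending only on $d$, with the following property. Let
$M\ge1$ and $1/\rho\ge1$ be tempered. Suppose that at time $\tau_0$, on a
complex ball $B(x_0,\rho)$, the variables, $\nu^{\pm1}$ and all
$e^{-\alpha_j}$ are tempered, and that $|W|\le M$ and $|D_a|\le M\rho$.
Then \eqref{adm} has an analytic solution for $|\tau-\tau_0|\le c_0/M$ on
$B(x_0,c_0\rho)$. There the variables are tempered and
$|\beta-\beta(\tau_0)|\le1$.
\end{lemma}

\begin{proof}
Propagate the coframe by
$\partial_\tau\hat\theta^a=-\sum_b NK_{ab}\hat\theta^b$, so that it stays
orthonormal. Since $\partial_\tau\log N=-N\tr K$, the equations imply a
closed system
\[
\dot W=L_1(DW)+L_2(W,W),\qquad \dot D=L_3(W,D),
\]
with $L_1$ linear and $L_2,L_3$ bilinear, all with constant coefficients.
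Indeed, the equations for $D$, $N\hat C$ and $\hat e_aN$ come from
differentiating their definitions. The remaining ones are \eqref{adm}, since
$N^2\mathrm{Ric}_g$, $N\nabla\nabla N$ and the normalized curls are linear
in $DW$ plus quadratic in $W$.

The system is invariant under $W=MW'$, $D=M\rho D'$, $\tau=\tau_0+\tau'/M$,
$x=x_0+\rho x'$. After this scaling the data are bounded by $1$ on the unit
ball. The Cauchy--Kovalevskaya theorem gives a solution bounded by $2$ on a
domain depending only on $d$. We recover $\hat\theta$ and $N$ from their
linear equations. The result agrees with the local analytic solution of
\eqref{adm}, so it solves \eqref{adm} on the whole domain.

For $c_0$ small, the matrix of $g(\tau)$ in the coframe
$\hat\theta(\tau_0)$ is close to $I$. Factor it as $m^{\top}m'm$, with $m$
upper unipotent and $m'$ diagonal, both close to $I$. Then
\[
\beta_a=\beta_a(\tau_0)-\tfrac12\log m'_{aa},\qquad
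\theta^a=\theta^a(\tau_0)
+\sum_{b>a}m_{ab}\,\bigl(e^{-(\beta_b-\beta_a)}\theta^b\bigr)(\tau_0).
\]
This proves the claims for $\beta$ and $\theta$. In case (EM),
$\nu g\E=\sum NE_a\hat\theta^a$ and $\nu g\B$ are tempered. Hence so are
$\dot\E$ and $\dot\B$ on a smaller ball. By the proof of Lemma \ref{l:eq},
the lower triangular frame components of $\dot\kappa$, which do not involve
$v$ or $P$, are then tempered. So are the others, because $g\dot\kappa$ is
symmetric. Thus $\kappa$, $v$ and $P$ are tempered, after decreasing $c_0$.
\end{proof}

\subsection{One collision}\label{s:collision}

Fix a wall $i$, and put
\[
\hat\beta=\beta-\frac{\alpha_i(\beta)}{\alpha_i(v)}\,v,\qquad
\Theta=\frac{|v|}{|\alpha_i(v)|}.
\]
Thus $\hat\beta$ is the point where free motion would meet the wall. We
evolve in two phases:
\begin{equation}\label{lapse}
\begin{aligned}
&\text{the \emph{flight}:}&&0\le\tau\le1,&
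\nu&=\frac{T+\frac12\log\bigl(\lambda_i^2/\alpha_i(v)^2\bigr)
-\alpha_i(\beta)}{\alpha_i(v)};\\
&\text{the \emph{bounce}:}&&0\le\tau\le2T,&
\nu&=-1/\alpha_i(v).
\end{aligned}
\end{equation}
In each case $\nu$ is computed from the data at the start of the phase.

\begin{proposition}\label{p:collision}
Let $0<\ell<r\le1$, $V>0$ and $G\ge1$. Suppose that on $\Lf[r]$:
\begin{enumerate}
\item[(a)] $\beta$, $G$, $1/\ell$ and $1/\alpha_i(v)$ are tempered,
$\re(\lambda_i^2/\alpha_i(v)^2)>0$, and $\alpha_i(v)<0$ at real points;
\item[(b)] $|\Lambda|+|\lambda_i^{-2}|\le C$, $|Z|\le G$,
$|v|\le V\le G\ell$, and $VG$ is sufficiently small;
\item[(c)] $\re\alpha_i(\beta)\ge2T$, and for $j\ne i$ both
$\re\alpha_j(\beta)\ge T/2$ and $\re\alpha_j(\hat\beta)\ge T^3\Theta$.
\end{enumerate}
If $T$ is large, the solution exists on $\Lf[r-\ell]$ through both phases.
Throughout, $\nu$ and the variables are tempered, and $e^{-\phi(\beta)}$ is
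negligible for each mixed $\phi$. The final values, marked by $+$, satisfy
\begin{gather}
v^+-S_iv\ \text{ is negligible},\qquad
|\beta^+-\hat\beta|\le CT\Theta,\qquad
\re\alpha_i(\beta^+)\ge\tfrac34T,\label{out1}\\
|\Lambda^+-\Lambda|\le CVG,\qquad |Z^+-Z|\le C(VG+V/\ell).\label{out2}
\end{gather}
\end{proposition}

\begin{proof}
For each phase we solve a model with the same initial values as the true
solution, and then compare the two. In both phases $\nu^{\pm1}$ is tempered
and $\nu>0$ at real points.

\emph{The flight model.} This is $\dot\beta=\nu v$, with the other variables
constant. It ends at a point $\hat\beta+O(T\Theta)$ where
$\alpha_i=T+O(\sqrt T)$. By (c) and convexity, $\re\alpha_j\ge T/2$ for all
$j$ throughout. The comparison below shows that the bounce starts negligibly
close to the end of this model.

\emph{The bounce model.} In Lemma \ref{l:eq} keep $\dot\beta=\nu v$ and the
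terms whose exponential is $e^{-2\alpha_i}$ or $e^{-4\alpha_i}$. We solve
this system in four steps.

(i) The coefficient $\lambda_i^2$ is constant in time. For $i\ge1$ this is
read from the equation for $P_{i,i+1}$. For $i=0$, both $\theta$ and
$\lambda_*$ are constant. In case (EM) we also use
$\theta^1(\curl(f\theta^1))=f\lambda_*$, which gives
\begin{equation}\label{rot}
\dot\E^1=\chi\lambda_*\B^1,\qquad \dot\B^1=-\chi\lambda_*\E^1 .
\end{equation}

(ii) Put $h=\alpha_i(\beta)-\frac12\log(\nu^2\lambda_i^2)$. Then
\[
\ddot h=e^{-2h}+2\zeta e^{-4h},\qquad \dot h(0)=-1,
\]
and $h(0)-T$ is negligible by \eqref{lapse}. Here $\zeta=0$, except for
$i=0$ in case (EM), where
$\zeta=\lambda_*^2/(4\nu^2\lambda_0^4)=O(V^2G^2)$. The energy
$\omega^2=\dot h^2+e^{-2h}+\zeta e^{-4h}$ is conserved, and $\omega-1$ is
negligible. The function $\Phi=e^{2h}$ solves $\ddot\Phi=4\omega^2\Phi-2$,
so
\[
\Phi=\frac1{2\omega^2}+A_-e^{-2\omega\tau}+A_+e^{2\omega\tau},\qquad
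16\,\omega^4A_+A_-=1+4\zeta\omega^2,
\]
with $e^{-2T}A_--1$ negligible. All three terms of $\Phi$ have argument
close to zero. Therefore, uniformly on the complex tube,
\begin{equation}\label{cosh}
c\cosh^2(\tau-T)\le|e^{2h}|\le C\cosh^2(\tau-T),\qquad |\dot h|\le C,
\end{equation}
and $\dot h(2T)-1$ is negligible.

(iii) The vector $v$ moves parallel to $\alpha_i^\vee$, and
$\alpha_i(v)=\dot h/\nu$. Hence $|\nu v|\le C\Theta$ and
$|\beta-\hat\beta|\le CT\Theta$ throughout, and \eqref{out1} holds for the
model. By (c), $\re\alpha_j\ge T^2$ for $j\ne i$. By \eqref{cosh},
$e^{-\alpha_i}$ is tempered.

(iv) The remaining variables are found by integration. We use
$|1/\nu|\le CV$, \eqref{cosh}, and Cauchy estimates with a loss of radius
comparable to $\ell$.

If $i\ge1$, then $\mu_i=e^{-2h}/(\nu\lambda_i)$, so $\int\sup|\mu_i|\le CV$.
Only $\theta^i$, the $P_{i+1,b}$ and the $P_{ai}$ move, and their
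derivatives are $\mu_i$ times quantities constant in time. So $\theta^i$
becomes $\theta^i+f\theta^{i+1}$ with $f=O(V)$, $\partial\theta$ changes by
$O(V/\ell)$, and $P,\E^1,\B^1$ change by $O(VG)$. In case (V) a derivative
of $f$ could enter $\lambda_0$ only when $i=1$, through
$(df\wedge\theta^2)(e_{d-1},e_d)$. This vanishes because $d\ge4$. Thus
$\lambda_0$ also changes by $O(VG)$.

If $i=0$ in case (V), then $\int\sup|\mu_*|\le CV$, and only $P$ moves. By
\eqref{Q} it changes by $O(VG+V/\ell)$. Derivatives of $\mu_*$ enter only
$P_{1,d-1}$ and $P_{1d}$. Since $d\ge4$ these are not wall coefficients, so
the $\lambda_j$ change by $O(VG)$.

If $i=0$ in case (EM), then $\int\sup|\chi|\le CV$ and
$\int\sup|\mu_*|\le CV^3G$. By \eqref{rot}, $\E^1$ and $\B^1$ change by
$O(VG)$. Next, $\E$ and $\B$ change by $O(V/\ell)$, so they remain $O(G)$.
Finally $P$ changes by $O(VG+V^3G(G+1/\ell))$, which is $O(VG)$ by (b).

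Thus \eqref{out2} holds for the model in every case.

\emph{Comparison.} We show that in each phase, at a cost of $\ell/2$ in
radius, the true solution exists and is negligibly close to the model,
together with its first space derivatives. Since $1/V$ is tempered, this
will finish the proof.

After giving up $\ell/4$, the model and its first derivatives are tempered.
So the array $W$ computed from the model is bounded by $M/2$, for some
tempered $M\ge2$. Divide the phase into a tempered number of steps of length
at most $c_0/M$. Then choose $\rho$, with $1/\rho$ tempered, so that a loss
of $10\rho$ in each step adds up to less than $\ell/4$. Note that $M$ is
fixed before $\rho$.

Suppose that, at the start of each of the first $m$ steps, the solution is
within $e^{-T/8}$ of the model in $C^1$. Then $|W|\le M$ and the $D_a$ are
negligible, so Lemma \ref{l:short} applies at every point of the reduced
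tube. The solution therefore exists to the end of the $m$th step. It is
tempered, with constants independent of $m$, and $\beta$ stays within $O(1)$
of the model. By Lemma \ref{l:eq} and Cauchy's estimate, it satisfies the
model equations on the whole time interval so far, with errors which are
negligible in the flight and $O(e^{-T^2/2})$ in the bounce.

Now integrate from the start of the phase. For the flight this gives a
negligible difference at once. For the bounce, estimate the differences in
the order (i)--(iv). Gronwall's inequality costs a factor $e^{CT}$ in (ii),
because $\re h\ge-C$, and a bounded factor in \eqref{rot}. The other
operations are a fixed number of products, time integrations and Cauchy
estimates with loss $\rho$, and each costs a tempered factor. So the
difference is negligible in $C^1$, with constants independent of $m$. For
large $T$ it is less than $e^{-T/8}$, which closes the induction.
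\end{proof}

\begin{remark}
For vacuum with $d=3$ we have $P_{1,d-1}=\lambda_1/2$. Step (iv) then bounds
the change in the wall coefficients only by $O(VG+V/\ell)$, which is not
summable in the induction below.
\end{remark}

\section{Finite time leaves}\label{s:leaves}

\subsection{Typical orbits}

Put $R_n=(-\ip{q_n}{q_n})^{1/2}$ and $\delta=10^{-3}$. The following bounds
play the role of the growth conditions on continued fractions in
\cite{RT1,BD}.

\begin{lemma}\label{l:typical}
For almost every $(q,p)$ the sequence $R_n\ge1$ is increasing, and there is
$C_0$ such that, for all $n$ and all $j\ne i_n$,
\begin{equation}\label{typ}
\begin{gathered}
|q_n|+\|w_n\|\le C_0R_n^{1+\delta},\qquad |p_n|\le C_0R_n^{-1+\delta},\\
\alpha_j(q_n)\ge C_0^{-1}R_n^{1-\delta},\qquad
-\alpha_{i_n}(p_n)\ge C_0^{-1}R_n^{-1-\delta},\\
n+1\le C_0R_n^\delta,\qquad \log R_n\le C_0(n+1).
\end{gathered}
\end{equation}
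\end{lemma}

\begin{proof}
Write $q+tp=e^s\gamma$ with $\ip\gamma\gamma=-1$. Then $s$ is hyperbolic
arclength along $\gamma$, and $p=-\ip qp\,e^{-s}(\gamma+\gamma')$. Fold this
line into $\mathcal C$. If the $n$th collision has time $s_n$, position
$\gamma_n$ and incoming direction $\gamma_n'$, then
\[
R_n=e^{s_n},\qquad q_n=R_n\gamma_n,\qquad
p_n=-\ip qp\,R_n^{-1}(\gamma_n+\gamma_n').
\]
Also $|\gamma_n'|\le C|\gamma_n|$ and
$\|w_n\|\le Ce^{\operatorname{dist}(q,w_nq)}\le CR_n|\gamma_n|$.

The billiard flow preserves the finite Liouville measure. It is a factor of
the geodesic flow of a hyperbolic manifold of finite volume, so it is
ergodic \cite{Hopf}. The mean number of collisions per unit time in a given
set is proportional to its \emph{collision measure}. On the $i$th face this
is $|\alpha_i(\gamma')|$ times area times angular measure, up to a constant.

The volume of $\Delta\cap\{|\gamma|>t\}$ is $O(t^{-c})$. By the
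Borel--Cantelli lemma, almost surely $|\gamma(s)|\le e^{\delta's}$ for large
$s$, for any fixed $\delta'>0$. The collisions with
$|\gamma|\le e^{\delta'(m+1)}$ have measure $O(e^{C\delta'm})$. Among them,
those where $|\alpha_i(\gamma')|$ or some $\alpha_j(\gamma)$ with $j\neq i$
is less than $e^{-\delta m}$ have measure $O(e^{C\delta'm-\delta m})$. To
see this, note that area on a face is proportional to the volume of the cone
below it, and that the $\alpha_j$ are linear coordinates on that cone.

Take $\delta'\ll\delta$, and apply Markov's inequality and the
Borel--Cantelli lemma. For large $m$, the time interval $[m,m+1]$ contains
none of these bad collisions, and at most $e^{\delta m}$ collisions in all.
This gives every bound except the last. The last holds because collisions
have positive frequency, by the ergodic theorem.
\end{proof}

By Fubini's theorem we may fix $q$ so that \eqref{typ} holds for $p=p(u)$
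and almost every $u$. Choose a compact set $\U\subset(-1,1)^{d-2}$, of
measure at least $(1-\eta/2)2^{d-2}$, on which $C_0$ is uniform. For
$u\in\U$ we have $\sum R_n^{-1/4}\le C$.

\begin{lemma}\label{l:poly}
If $u\in\U$, $U\in\C^{d-2}$ and $|U-u|\le1/R_n$, then
$|w_np(U)-p_n|\le CR_n^\delta|U-u|$.
\end{lemma}

\begin{proof}
For real $U$ the vector $w_np(U)$ is future null, so its Euclidean norm is
$f(U)=\tr w_np(U)$. This is a nonnegative quadratic polynomial with Hessian
$O(R_n^{1+\delta})$, and $f(u)=O(R_n^{-1+\delta})$. Nonnegativity gives
$\nabla f(u)=O(R_n^\delta)$. So the quadratic map $w_np$ is
$O(R_n^{-1+\delta})$ on the real ball of radius $1/R_n$ about $u$. Rescale
this ball and use the equivalence of norms on quadratic polynomials.
\end{proof}

\subsection{The induction}

Constants may now depend on $q,A,C_0$, but not on $n$, $u\in\U$, the data,
or the parameters $\sigma,\eps,H$. We first choose $\sigma>0$ small, and
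then $\eps_0\ll\sigma$. Put
\[
T_n=(n+\log H)^2,\qquad r_n=\frac{\sigma R_n^{-3/2}}{n+1},\qquad
\ell_n=\frac{r_n}{4(n+2)} .
\]
Then $r_{n+1}\le r_n-4\ell_n$ and $\ell_n\ge c\sigma R_n^{-3/2-2\delta}$. At
stage $n$ the words tempered and negligible refer to $T_n$. By \eqref{typ},
the quantities $H$, $1/\eps$, $R_{n+1}$, $\|w_{n+1}^{\pm1}\|$, $1/\ell_n$
and $1/r_{n+1}$ are tempered. A sum of negligible quantities over the stages
$j\ge n$ is negligible at stage $n$. It is at most $\eps$, and it is
$O(e^{-n^2/5})$.

From now on a subscript $n$ on $\beta,v,\Lambda,Z$ denotes the value after
$n$ collisions. Define $\Pi_n$, $m_n$, $U_n$, $t_n$ by
\begin{equation}\label{Pi}
\Pi_n=\eps^{-1}w_n^{-1}v_n=m_n\bigl(p(U_n)+t_nf_-\bigr).
\end{equation}
When $\Pi_n$ is close to $p(y)$, these are holomorphic functions of $\Pi_n$,
and $\ip{\Pi_n}{\Pi_n}=-2m_n^2t_n$.

Define $c_n\in\C$ and $z_n\in\C^d$ by
\[
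\beta_n=Hc_n\,w_nq+z_n,\qquad \ip{z_n}{p_n}=0 .
\]
For $z$ orthogonal to $p_n$ put $\|z\|=\ip z{\bar z}^{1/2}$. This seminorm
is preserved by the reflections and is unchanged by adding multiples of
$p_n$. We have $\|z\|\le|z|$, with equality for the representative of
$z+\C p_n$ which has trace zero.

Let $A_1\ge1$ be twice a bound for $|Z_0|$ on the polydisc of radius $3/2$,
depending only on $A$.

\begin{proposition}\label{p:leaves}
Let $u\in\U$. For each $n$ there is a graph
$\Lf^{(n)}=\{y=Y_n(x^1,x^d)\}$ over $[-1,1]^2$, contained in $[-1,1]^d$,
such that the solution exists on $\N^{(n)}=\Lf^{(n)}[r_n]$ through the
collisions with walls $i_0,\dots,i_{n-1}$ and parameters
$T_0,\dots,T_{n-1}$. On $\N^{(n)}$:
\begin{enumerate}
\item[(I1)] $\Pi_n$ is within $\sigma$ of $p(y)$ in $C^1$, and $U_n=u$ on
$\Lf^{(n)}$;
\item[(I2)] $|\Lambda_n-\Lambda_0|\le\sigma$ and $|Z_n|\le A_1R_n^{2/3}$;
\item[(I3)] $|c_n-1|\le\sqrt\sigma$ and $\|z_n\|\le\sqrt\sigma HR_n^{2/3}$;
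\item[(I4)] $|\beta_n|\le2(C_0+|q|)HR_n^{1+\delta}$,
$\re\alpha_{i_n}(\beta_n)\ge2T_n$, and $\re\alpha_j(\beta_n)\ge T_n/2$ for
all $j$.
\end{enumerate}
Moreover $\Pi_{n+1}-\Pi_n$ and $Y_{n+1}-Y_n$ are negligible, and
$\N^{(n+1)}\subset\Lf^{(n)}[r_n-3\ell_n]$.
\end{proposition}

\begin{proof}
For $n=0$ this follows from $(*)$ and the implicit function theorem, with
$Y_0=u+O(\eps)$. Suppose it holds up to $n$, and write $R=R_n$ and $i=i_n$.

\emph{The hypotheses of Proposition \ref{p:collision}.} We check them on
$\Lf^{(n)}[r_n-\ell_n]$. By (I2) and (I4), the right side of \eqref{ham} is
negligible there. Hence $t_n$ is negligible. By (I1) we have
$m_n=1+O(\sigma)$ and $|U_n-u|\le2r_n$. So Lemma \ref{l:poly} gives
\[
v_n=\eps m_n\bigl(p_n+O(\sigma R^{-3/2+\delta})\bigr).
\]
With \eqref{typ}, this implies
\begin{equation}\label{dir}
\alpha_i(v_n)=\eps\alpha_i(p_n)(1+O(\sigma)),\quad
\Theta\le CR^{2\delta},\quad
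\Bigl|\frac{v_n}{\alpha_i(v_n)}-\frac{p_n}{\alpha_i(p_n)}\Bigr|
\le C\sigma R^{-1/2+4\delta}.
\end{equation}
By (I2) and $(**)$, $\lambda_i^2$ is within $O(\sigma)$ of a real number
larger than $A^{-2}$. This proves (a). For (b) take
$V=C\eps R^{-1+\delta}$, $G=A_1R^{2/3}$ and $\ell=\ell_n$, so that
\begin{equation}\label{VG}
VG\le C\eps R^{-1/4},\qquad
V/\ell\le C(\eps/\sigma)R^{1/2+3\delta}\le G .
\end{equation}

Let $\check\beta$ be the projection of $\beta_n$ along $p_n$ to the wall
$\alpha_i=0$. This projection has norm $O(R^{2\delta})$ and sends $w_nq$ to
$q_n$. By \eqref{dir} and (I4),
\begin{equation}\label{proj}
\check\beta=Hc_nq_n+O(R^{2\delta}\|z_n\|),\qquad
|\hat\beta-\check\beta|\le C\sigma HR^{1/2+5\delta}.
\end{equation}
Hence $\re\alpha_j(\hat\beta)\ge cHR^{1-\delta}$ for $j\ne i$, by (I3) and
\eqref{typ}. This exceeds $T_n^3\Theta$, because
$T_n\le C(\log H)^2R^{2\delta}$. With (I4) this proves (c). So the next
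collision takes place on $\Lf^{(n)}[r_n-2\ell_n]$.

\emph{The next leaf.} By \eqref{out1}, $\Pi_{n+1}-\Pi_n$ is negligible, and
so is its derivative on $\Lf^{(n)}[r_n-3\ell_n]$. Summing over the stages,
$\Pi_{n+1}$ is within $C\eps$ of $p(y)$ in $C^1$. In particular
$\partial_yU_{n+1}=I+O(\eps)$, while $U_{n+1}-u$ is negligible on
$\Lf^{(n)}$. So the equation $U_{n+1}=u$ has a unique solution $Y_{n+1}$
near $Y_n$. It is real, and $Y_{n+1}-Y_n$ is negligible, hence smaller than
$\ell_n$. Also $Y_{n+1}=u+O(\eps)$, so the new leaf lies in the cube. This
proves (I1) and the inclusion of the tubes.

\emph{The coefficients.} Sum \eqref{out2} over the stages, using \eqref{VG}
and $n+1\le C_0R^\delta$. We get
\begin{equation}\label{freeze}
|\Lambda_{n+1}-\Lambda_n|\le C\eps R^{-1/4},\quad
|\Lambda_{n+1}-\Lambda_0|\le C\eps,\quad
|Z_{n+1}-Z_0|\le C(\eps/\sigma)R^{1/2+4\delta}.
\end{equation}
This proves (I2).

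\emph{The position.} By \eqref{out1} and \eqref{proj}, the vector
$e=\beta_{n+1}-\check\beta$ is $O(\sigma HR^{1/2+5\delta})$. In particular
\begin{equation}\label{pos}
\beta_{n+1}=Hc_nq_n+O(\sqrt\sigma HR^{3/4}).
\end{equation}
Since $i_{n+1}\ne i$, this and \eqref{out1} give (I4). The reflection $S_i$
fixes $\check\beta$, so
\[
\check\beta\in Hc_nw_{n+1}q+S_iz_n+\C p_{n+1}.
\]
Write $e=a\,w_{n+1}q+e'$ with $\ip{e'}{p_{n+1}}=0$. Then
$a=\ip e{p_{n+1}}/\ip q{p(u)}=O(R^{-1+\delta}|e|)$ and
$|e'|\le CR^{2\delta}|e|$. Therefore
\[
|c_{n+1}-c_n|\le C\sigma R^{-1/2+6\delta},\qquad
\|z_{n+1}\|\le\|z_n\|+C\sigma HR^{1/2+7\delta}.
\]
Summing gives $|c_{n+1}-1|\le C\sigma$ and
$\|z_{n+1}\|\le C\sigma HR^{1/2+8\delta}$, which proves (I3).
\end{proof}

\section{The infinite time leaves}\label{s:limit}

\subsection{Convergence and smoothness}

By Proposition \ref{p:leaves} the $Y_n$ converge to a function
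$Y(\cdot,u)$, and $Y-Y_n$ is negligible at stage $n$. So its graph
$\Lf^{(\infty)}(u)$ lies in every $\N^{(n)}$, and
\begin{equation}\label{Un}
U_n-u\ \text{ is negligible at points negligibly close to }\Lf^{(\infty)}(u).
\end{equation}
The equations defining $Y_n$ and $Y_{n+1}$ can also be solved for complex
$(x^1,x^d)$ within $r_{n+1}/4$ of the square, and the difference is still
negligible. By Cauchy's estimate, each derivative of $Y_{n+1}-Y_n$ is
summable in $n$. Hence $\Lf^{(\infty)}(u)$ is smooth.

\subsection{Measure}

We first note that the construction is canonical.

\begin{lemma}\label{l:canon}
If a real point lies in $\N^{(n)}(u)\cap\N^{(n)}(u')$, then the two orbits
have the same first $n$ walls, and the two functions $U_n$ agree near that
point.
\end{lemma}

\begin{proof}
Suppose that the data at stage $j<n$ agree near the point. By (a) and (c) of
Proposition \ref{p:collision}, the next wall is the one through which the
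ray $\beta_j+\R_+v_j$ leaves $\mathcal C$. So it is the same for $u$ and
$u'$. Since $T_j$ does not depend on $u$, the lapses \eqref{lapse} are also
the same. By uniqueness of analytic solutions, the data at stage $j+1$
agree.
\end{proof}

\begin{lemma}\label{l:lip}
Let $x\in\Lf^{(\infty)}(u)$ and $x'\in\Lf^{(\infty)}(u')$ have the same
first and last coordinates, and middle coordinates $y,y'$. Then
$|(u-u')-(y-y')|\le C\sigma|y-y'|$.
\end{lemma}

\begin{proof}
Use the radii $r_n$ belonging to $u$. Suppose that $|x-x'|\le r_n/2$. Then
the segment from $x$ to $x'$ lies in $\N^{(n)}(u)$. By (I1),
\[
|U_n(x)-U_n(x')-(y-y')|\le C\sigma|y-y'| .
\]
By \eqref{Un} and Lemma \ref{l:canon}, both $U_n(x)-u$ and $U_n(x')-u'$ are
negligible, hence at most $\sigma r_{n+1}$. For $n=0$ these facts hold with
no restriction on $|x-x'|$, by $(*)$. If $x\ne x'$, take the largest $n$
with $|x-x'|\le r_n/2$, or $n=0$ if there is none. Then $r_{n+1}<2|y-y'|$
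and the claim follows. If $x=x'$, let $n\to\infty$.
\end{proof}

Let $X$ be the union of the leaves $\Lf^{(\infty)}(u)$, $u\in\U$, and let
$u(x)$ be the parameter of the leaf through $x$. By Lemma \ref{l:lip},
$Y(x^1,x^d,\cdot)$ is bi-Lipschitz on $\U$ with constants $1+O(\sigma)$.
Hence $X$ is a homeomorphic image of $[-1,1]^2\times\U$. It is compact, and
$u$ is continuous. By Fubini's theorem, $X$ has measure at least
$(1-C\sigma)(1-\eta/2)2^d\ge(1-\eta)2^d$, and preimages of null sets under
$u$ are null.

\subsection{Causal geometry}

Fix $x\in X$. Consecutive phases have different lapses, but each extends
slightly beyond their common slice and induces the same data on it. By local
geometric uniqueness they join to form a smooth solution.

The coordinate speed of a causal curve is at most $\sum|D_a|$, which is
negligible by Proposition \ref{p:collision}. Bound it in each stage by a
positive negligible constant. Concatenate the time intervals, and let
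$\varrho(\tau)$ be twice the integral of this bound from $\tau$ onwards.
Stage $n$ lasts for time $1+2T_n$, so $\varrho$ is negligible during it.
Hence the solution is defined on
\[
\M_x=\{(\tau,x'):\tau\ge0,\ x'\in\R^d,\ |x'-x|<\varrho(\tau)\}.
\]
Let $\Sigma_n$ be the slice at the start of stage $n$. Along a past directed
causal curve, $\varrho(\tau)-|x'-x|$ increases. So the curve stays in a
compact part of $\M_x$ until it reaches $\Sigma_0$. Thus $\M_x$ is a future
Cauchy development of $\Sigma_0$, and it embeds in the maximal globally
hyperbolic development \cite{CBG}. This proves (1).

Since $J^{d-1}=\prod_ce^{-(\tr\beta-\beta_c)}$, both $J$ and $N$ are
negligible. So causal curves in $\M_x$ have finite length.

Join the centre of $\Sigma_n$ to $\Sigma_0$ by a longest causal curve. It is
a timelike geodesic normal to $\Sigma_0$, and it lies in the set
$\{|x'-x|\le\varrho/2\}$. Take a limit point of the initial points as
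$n\to\infty$. For each $m$, the part of this set up to $\Sigma_m$ is
compact. By continuous dependence, the normal geodesic from the limit point
can leave that part only through $\Sigma_m$. By global hyperbolicity it must
leave. So it crosses every $\Sigma_m$.

\subsection{Asymptotics}

On $\Sigma_n$, both $U_n-u(x)$ and $t_n$ are negligible. By \eqref{Pi}, so
is $v_n-\eps m_np_n$. In the orthonormal frame, $JK$ has diagonal $v_n$ and
negligible off-diagonal entries $e^{-(\beta_b-\beta_a)}P_{ab}$. Since
$1/(\eps\tr p_n)$ is tempered, the first part of (2) follows. By
\eqref{pos}, $\beta_{n+1}$ is a positive multiple of
$\gamma_n+O(R_n^{-1/4})$, and $|\gamma_n|\le C_0R_n^\delta$. So the
hyperbolic distance in (2) is $O(R_n^{-1/4+\delta})$. Statement (3) follows
from \eqref{freeze} and $(**)$.

To compute the curvature on $\Sigma_n$, form $W$ and $D$ with $\nu=1$. All
their components are negligible, except for the diagonal $v=v_n$ of $JK$.
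The Gauss and Codazzi equations and the field equations then give, for the
Kretschmann scalar $\mathcal K$,
\[
J^4\mathcal K=4\sum_av_a^2(\tr v-v_a)^2+4\sum_{a<b}v_a^2v_b^2
+\text{negligible}.
\]
The reflections $S_1,\dots,S_{d-1}$ generate a finite group and $p_n\to0$,
so $i_n=0$ infinitely often. For such $n$, $\alpha_0(v)$ is negative with
tempered inverse. The form $\alpha_0$ has nonnegative coefficients, so the
same is true of some component $v_a$. Since $\tr v>0$, we get
$J^4\mathcal K\ge v_a^4$. As $J$ is negligible, $\mathcal K\to\infty$
uniformly on these discs. This proves (4) and completes the proof of the
Main Theorem.

\subsection{Statistics}

It remains to prove the Corollary. By (2) and the absolute continuity of
$u$, it suffices to prove it for almost every billiard orbit from $q$.

In case (V) the faces of $\Delta$ are simplices of dimension at least two,
so they have finite volume. The collision measure is therefore finite, and
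it is ergodic because the flow is. By the ergodic theorem and Fubini's
theorem, for almost every $q$ and almost every $u$ the points $p_n/\tr p_n$
equidistribute with respect to the image of the normalized collision
measure. Every future null ray outside $\mathcal C$ has $\alpha_i<0$ for
some $i$, and is then an incoming direction at each point of that face. Only
finitely many null rays lie in $\mathcal C$, so the image measure has full
support.

In case (EM), $S_1$ and $S_2$ permute the components, and
$S_0v=(-v_1,v_2+2v_1,v_3+2v_1)$. Up to order and scale, a null vector with a
negative component is $(-\xi,1+\xi,\xi(1+\xi))$ with $\xi\ge1$. A collision
with the wall $0$ replaces $\xi$ by $\xi-1$ if $\xi\ge2$. Otherwise it
replaces $\xi$ by $1/(\xi-1)$, and a new \emph{era} begins. So the lengths
of the eras are the partial quotients of the initial $\xi$, which is a
piecewise M\"obius function of $u$. The stated frequencies are given by the
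Gauss--Kuzmin law. \qed

\end{document}
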